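\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title{The Spherical Space Form Problem for Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a finite group $G$ act freely on a sphere. By theorems of Smith and Milnor, every abelian subgroup of $G$ is cyclic and $G$ has at most one involution. Madsen, Thomas and Wall proved that these are the only restrictions, although many such groups have no free action by isometries of a round sphere. We show that positive Ricci curvature imposes no further restriction: every such group acts freely and isometrically on a standard smooth sphere with a metric of positive Ricci curvature, in infinitely many dimensions. In particular, the nonabelian group of order $21$ and all the groups $SL_2(p)$ with $p\geq 7$ prime are fundamental groups of Ricci positive manifolds covered by a sphere. None of these manifolds is homotopy equivalent to a closed manifold of constant curvature, in contrast with Hamilton's theorem in dimension three.
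\end{abstract}

\section{Introduction}

This paper concerns finite groups $G$ which act freely on a sphere $S^n$ and preserve a Riemannian metric $g$ with
\begin{align}\label{con:Ricci}
\Ric(g)>0\, .
\end{align}
The existence of a free action already restricts the group. By work of Smith and of Milnor \cite{Mi}, see also the survey \cite{Hb}, we must have that
\begin{gather}
\text{every abelian subgroup of $G$ is cyclic}\, ,\label{con:abelian}\\
\text{$G$ has at most one element of order two}\, .\label{con:involution}
\end{gather}
Asking for the metric to be round restricts it further.

\begin{definition}
A representation of a finite group is \emph{free} if no element other than the identity fixes a nonzero vector. We call the group \emph{linear} if it has a nonzero free complex representation.
\end{definition}

The linear groups are the fundamental groups of closed manifolds of constant positive curvature, and they are classified in \cite{Wo}. A linear group has no nonabelian subgroup of order $pq$, with $p$ and $q$ prime. Lee and Petrie found the first free actions of nonlinear groups on spheres, see \cite{Pe}, \cite{Hb}. Madsen, Thomas and Wall \cite{MTW} then solved the topological problem by showing that (\ref{con:abelian}) and (\ref{con:involution}) are sufficient.

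Condition (\ref{con:Ricci}) lies between these two problems. In dimension three it forces $G$ to be linear, by Hamilton's theorem \cite{H}. In higher dimensions, positive scalar curvature on topological space forms was studied by Kwasik and Schultz \cite{KS}, and Geiges and Thomas \cite{GT} raised the problem of finding metrics of positive Ricci curvature on nonlinear space forms. There are Ricci positive space forms which are not diffeomorphic to round ones, for instance among quotients of Brieskorn spheres \cite{ST}. However, in all the examples known to us the fundamental group is linear. This leaves the question:

\begin{quote}
Which finite groups act freely and isometrically on a sphere of positive Ricci curvature?
\end{quote}

Our main theorem says that the answer is the topological one.

\begin{theorem}\label{t:main}
For a finite group $G$ the following are equivalent:
\begin{enumerate}
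\item $G$ acts freely by homeomorphisms on some sphere.
\item $G$ satisfies (\ref{con:abelian}) and (\ref{con:involution}).
\item There is an integer $N(G)$ such that, for every positive $n\equiv -1 \bmod N(G)$, the group $G$ acts freely and isometrically on $(S^n,g)$ for some smooth metric $g$ with $\Ric(g)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The sphere in the third statement has its standard smooth structure. The action and the metric are constructed together; we do not claim that a given free action preserves such a metric.
\end{remark}

Nonabelian groups of odd order $pq$, and the groups $SL_2(p)$ with $p\geq 7$ prime, satisfy (\ref{con:abelian}) and (\ref{con:involution}) but are not linear \cite{Wo}. We thus have the following application.

\begin{theorem}\label{t:examples}
Let $G$ be a nonabelian group of order $pq$ with $p,q$ odd primes, or let $G=SL_2(p)$ with $p\geq 7$ prime. Then in infinitely many dimensions there is a closed manifold with $\Ric>0$ and fundamental group $G$ whose universal cover is diffeomorphic to the sphere. It is not homotopy equivalent to any closed manifold of constant curvature.
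\end{theorem}

The metrics come from a general construction, which uses the following data. All vector bundles carry invariant inner products.
\begin{enumerate}
\item[(a)] An orthogonal action of $G$ on a unit sphere $U$ of dimension $u\geq 3$, and a finite invariant set $F\subseteq U$.
\item[(b)] A $G$-vector bundle $\xi$ over $U$ of rank $l\geq u+3$. We write $B=S(\xi)$ for its sphere bundle and $S_x=S(\xi_x)$ for the fibers.
\item[(c)] A closed invariant submanifold $Z\subseteq B$ of codimension at least three, disjoint from $S_x$ for $x\in F$. We write $Y$ for the complement in $B$ of a thin open tube around $Z$.
\item[(d)] A $G$-vector bundle $\zeta$ over $Y$ of rank $b=l-u$, and a $G$-equivariant family of bundle isometries $\tau_x:T_xU\oplus\zeta|_{S_x}\to S_x\times\xi_x$, for $x\in F$.
\end{enumerate}
Let $W_0$ be the unit disc bundle of $\zeta\oplus\RR$ over $Y$, and let $e=(0,1)\in\zeta\oplus\RR$. The sphere $S_x\times\{e\}\subseteq\partial W_0$ has normal bundle $T_xU\oplus\zeta|_{S_x}$. Attaching a handle along it with framing $\tau_x$, for each $x\in F$, and smoothing corners, we obtain the $G$-manifold
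\begin{align}\label{e:W}
W^{2l}=W_0\cup\bigcup_{x\in F}D(\xi_x)\times D(\xi_x)\, .
\end{align}

\begin{theorem}\label{t:construction}
For any data (a)--(d), the manifold $\partial W$ has a $G$-invariant metric with $\Ric>0$.
\end{theorem}

When $Z$ is a point, the passage from $B\times S^b$ to $\partial(Y\times D^{b+1})$ is the surgery of Sha and Yang \cite{SY}. Surgery with a twisted framing was treated by Wraith \cite{Wr}. Here $Z$ need not be totally geodesic, and we know nothing about its curvature. This matters because in our application $Z/G$ is itself a topological space form, produced by surgery theory. To attach the handles we use the necks with fixed cross sectional volume form of Colding and Naber \cite{CN}.

We prove Theorem \ref{t:construction} in Section \ref{s:geometry}. In Section \ref{s:topology} we choose the data so that $\partial W$ is a sphere with a free action. The dimensions we obtain are very large, and we leave the following open.

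\begin{question}
Does the nonabelian group of order $21$ act freely on $S^5$ preserving a metric of positive Ricci curvature?
\end{question}

\section{Proof of Theorem \ref{t:construction}}\label{s:geometry}

Second fundamental forms are taken with respect to the outward normal, so that Euclidean balls have $\II>0$. Every construction in this section is equivariant for any compact group preserving its data. We use two standard facts.

The first is Perelman's gluing lemma \cite{P}, see also \cite{BWW}. Suppose two compact manifolds with $\Ric>0$ are glued by an isometry between boundary components, and the sum of the second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighborhood of the seam, keeping $\Ric>0$. The smoothing is an interpolation in normal coordinates, and is equivariant.

The second concerns a connection metric on a closed fiber bundle with compact structure group, where both base and fiber have $\Ric>0$. Let $\Ric_c$ be the Ricci tensor after the fiber metric is multiplied by $c$. Then $\Ric_c>0$ for small $c$, uniformly in compact families. Moreover, if $\Ric_1>0$, then $\Ric_c>0$ for all $0<c\leq 1$. Indeed, for $X$ horizontal and $V$ vertical, \cite[9.70]{Be} gives
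$$
\Ric_c(X+V,X+V)=\Ric_1(X+cV,X+cV)+(1-c^2)\Ric_{\rm fiber}(V,V)+2(1-c)|A_X|^2\, ,
$$
where $A$ is the O'Neill tensor.

We also recall that for a metric $ds^2+g_s$, whose level sets have shape operator $A$ and mean curvature $H=\tr A$, we have
\begin{align}\label{e:slices}
\Ric(\partial_s,\partial_s)&=-\partial_sH-|A|^2\, ,\qquad \Ric(\partial_s,\cdot)=\operatorname{div}A-dH\, ,\notag\\
\Ric^{\rm tan}&=\Ric(g_s)-\partial_sA-HA\, .
\end{align}
The second identity is on vectors tangent to the level sets, and the third is an identity of endomorphisms.

\subsection{Necks}

Our first lemma fills in a collapsing family of boundary metrics with a uniform amount of convexity. The neck in its proof is a version of \cite[Lemma 2.1]{CN} on a finite interval.

\begin{lemma}\label{l:neck}
Let $C$ be compact with $\Ric>0$, and let $L^d$, $d\geq 2$, be a boundary component with $\II\geq 0$. Let $g_t$, $t\in(0,t_0]$, be a smooth family of metrics on $L$ such that:
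\begin{enumerate}
\item $\Ric(g_t)\geq g_t$.
\item $\Vol(g_t)$ is nondecreasing in $t$ and tends to $0$ as $t\to 0$.
\item $g_{t_0}$ is joined to the boundary metric of $C$ by a path of metrics with $\Ric>0$.
\end{enumerate}
Then for all small $t$ there is a metric on $C$ with $\Ric>0$ which induces $g_t$ on $L$ and has $\II\geq \frac{1}{2\sqrt d}$ there. Outside a collar of $L$ it is a constant multiple of the original metric.
\end{lemma}

\begin{proof}
After a small conformal change near $L$ which fixes the boundary metric, we may assume $\II>0$. Join the boundary metric to $g_{t_0}$ and then to $g_t$, and rescale every metric on this path to have the volume of $g_t/d$. This gives a smooth path $\gamma_s$, $s\in[0,1]$, with $\gamma_1=g_t/d$, which we take to be constant near its ends. On the second part of the path the scaling factors are at most $1/d$. On the first part they tend uniformly to $0$ with $t$. Hence for small $t$ we have $\Ric(\gamma_s)\geq d\,\gamma_s$, and the rescaling of $C$ with boundary metric $\gamma_0$ has $\II>1$.

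Fix such a $t$. By Moser's argument \cite{Mo}, after pulling back by an isotopy we may assume that the volume form of $\gamma_s$ is independent of $s$. The isotopy can be generated by gradient fields, and is then equivariant. For small $\delta>0$ consider
$$
dr^2+\rho(r)^2\gamma_{2\delta\log r}\, ,\qquad \rho=r^{1-\delta}\, ,\qquad 1\leq r\leq e^{1/(2\delta)}\, .
$$
Here $r/2\leq\rho\leq r$ and $1/2<\rho'<1$. The shape operator is $\rho'/\rho+E$, where $E$ is trace free. With respect to $\gamma_s$ we have $|E|+|\operatorname{div}E|+r|E'|\leq C_0\delta/r$, with $C_0$ independent of $\delta$. For a unit vector $X$ tangent to $L$, (\ref{e:slices}) gives
\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=d\,\delta(1-\delta)-r^2|E|^2=d\,\delta+O(\delta^2)\, ,\\
r^2\Ric(\partial_r,X)&=O(\delta)\, ,\qquad r^2\Ric(X,X)\geq 1-O(\delta)\, .
\end{align*}
Thus $\Ric>0$ for small $\delta$. The inner boundary has metric $\gamma_0$ and $\II=-(1-\delta)$, so we may glue in the rescaled $C$. After scaling the result so that the outer boundary has metric $\gamma_1$, it has $\II=\rho'>1/2$. Multiplying the metric by $d$ finishes the proof.
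\end{proof}

\subsection{Tubes}

The next lemma is the main estimate. In a product with a small fiber, it removes a tube around an arbitrary submanifold of the base and leaves an almost totally geodesic boundary. The fiber shrinks like a small power of the distance, as in \cite{HNW}, while the directions along the submanifold expand, as in \cite{PW}.

Let $(N^m,g)$ be compact with $\Ric>0$, and let $Z$ be a closed submanifold of its interior, of codimension $q\geq 3$. Near $Z$ write $g=dr^2+g_r$, where $r$ is the distance to $Z$. On the level sets of $r$, let $\Pi$ be the orthogonal projection onto the tangent spaces of the normal spheres.

\begin{lemma}\label{l:tube}
Let $k\geq 2$ and $\Lambda\geq q$, and put $\alpha_0=\frac{1}{16m}$ and $\beta_0=\frac1{4k}$. For every small $r_0>0$ there are a metric $\tilde g$ and a positive function $w$ on $N\setminus Z$, equal to $g$ and $1$ for $r\geq r_0$, and radii $r_\epsilon\to 0$, with the following properties. For all small $\epsilon$, and every closed $(\Phi^k,\gamma)$ with $\Ric(\gamma)\geq\gamma$:
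\begin{enumerate}
\item The metric $\tilde g+\epsilon^2w^2\gamma$ has $\Ric>0$ on $\{r\geq r_\epsilon\}\times\Phi$.
\item After a constant rescaling, the boundary $\{r=r_\epsilon\}\times\Phi$ has metric $r_\epsilon^{-2}g_{r_\epsilon}+\gamma$ and shape operator
$$
\Lambda^{-1}\big(\alpha_0-\Pi+O(r_\epsilon)\big)\oplus\big(-\Lambda^{-1}\beta_0\big)\, .
$$
In particular, $|\II|\leq 2/\Lambda$ in the operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
A dot will denote $r\partial_r$. The rescaled shape operator $\cA=r\nabla^2r$ of the level sets satisfies $\cA=\Pi+O(r)$. The Riccati equation gives $\dot\cA=\cA-\cA^2+O(r^2)=O(r)$. Hence by (\ref{e:slices}),
\begin{align}\label{e:level}
r^2\Ric(g_r)=r^2\Ric_g^{\rm tan}+\dot\cA+(\tr\cA-1)\cA=(q-2)\Pi+O(r)\, .
\end{align}

Let $v(r)\in[0,1]$ be a smooth function vanishing for $r\geq r_0$, to be chosen. Put
$$
\lambda=1+(\Lambda-1)v\, ,\qquad \alpha=\alpha_0v\, ,\qquad\beta=\beta_0v\, .
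$$
Define $\phi$ and $w$ by $\dot\phi=-\alpha$ and $\dot w=\beta w$, with $\phi=0$ and $w=1$ for $r\geq r_0$, and set
$$
\tilde g=e^{2\phi}\big(\lambda^2dr^2+g_r\big)\, ,\qquad h=re^\phi\, .
$$
For $\tilde g$ the unit normal to the level sets is $(\lambda h)^{-1}r\partial_r$, and their shape operator is $(\lambda h)^{-1}(\cA-\alpha)$.

The Ricci tensor of the warped product has no terms mixing $N$ and $\Phi$, and on $N$ it equals $\Ric(\tilde g)-k\,w^{-1}\tilde\nabla^2w$. Let $\mathcal R$ be $(\lambda h)^2$ times this tensor. We compare its components with those of $\Ric_g$ in corresponding orthonormal frames adapted to the level sets. Put $\kappa=k\beta-(m-2)\alpha$. Then (\ref{e:slices}) gives
\begin{align*}
\mathcal R^{\rm rad}&=r^2\Ric_g^{\rm rad}-\alpha(m-1-\tr\cA)+k\beta(1-\alpha-\beta)+O(|\dot v|)\, ,\\
\mathcal R^{\rm tan}&=r^2\Ric_g^{\rm tan}+(\lambda^2-1)r^2\Ric(g_r)+\alpha(\tr\cA-1)-\kappa(\cA-\alpha)+O(|\dot v|)\, ,\\
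\mathcal R^{\rm mix}&=\lambda\, r^2\Ric_g^{\rm mix}\, .
\end{align*}
The error terms collect the multiples of $\dot\alpha$, $\dot\beta$ and $\dot\lambda/\lambda$. By our choice of constants,
$$
k\beta(1-\alpha-\beta)-\alpha(m-q)\geq \frac v8-\frac v{16}\geq\alpha_0v\, .
$$
Since $0\leq\kappa\leq v/4$ and $\lambda^2-1\geq v$, we also have
$$
(\lambda^2-1)(q-2)\Pi+\alpha(q-2)-\kappa(\Pi-\alpha)\geq\alpha_0v\, .
$$
Together with (\ref{e:level}) this yields
\begin{align}\label{e:key}
\mathcal R\geq r^2\Ric_g+\alpha_0v-C_1\big(|\dot v|+rv\big)\, ,
\end{align}
where $C_1$ is independent of $v$ and $r_0$.

Let $c=\alpha_0/(2C_1)$ and assume $r_0\leq c$. Choose a smooth concave nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(s)=s$ near $0$ and $\psi(s)=1$ for $s\geq 2$. Choose a cutoff $\chi(r)\geq 0$ equal to $1$ for $r\leq r_0/2$ and to $0$ near $r_0$ and beyond. We set
$$
v=\psi\big(\delta\chi(r)r^{-c}\big)\, .
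$$
For $r\leq r_0/2$ concavity gives $|\dot v|\leq cv$, so (\ref{e:key}) implies $\mathcal R\geq r^2\Ric_g>0$. On $[r_0/2,r_0]$ we have $v+|\dot v|=O(\delta)$, so $\mathcal R>0$ there once $\delta$ is fixed sufficiently small.

On some interval $(0,r_1]$ we have $v=1$, and there $h/w$ is a constant multiple of $r^{1-\alpha_0-\beta_0}$. For small $\epsilon$ define $r_\epsilon<r_1$ by $h=\epsilon w$. Taking $r_1$ small, the Ricci curvature in the $\Phi$ directions on $[r_\epsilon,r_1]$ is at least
$$
\frac1{\epsilon^2w^2}-\frac{\beta_0(\tr\cA-1+\kappa)}{\Lambda^2h^2}\geq\frac1{h^2}\Big(1-\frac{\beta_0q}{\Lambda^2}\Big)>0\, .
$$
On the compact set $\{r\geq r_1\}$ it is at least $(\epsilon w)^{-2}-O(1)$. This proves the first claim. The second follows on dividing the metric by $h(r_\epsilon)^2$, since the outward normal points toward $Z$.
\end{proof}

When the fiber is a sphere, the new boundary can be closed up.

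\begin{lemma}\label{l:drill}
Let $k\geq 2$, and let $T$ be a thin open tube around $Z$. For every small $r_0$ and all sufficiently small $\epsilon$, the manifold
$$
\big((N\setminus T)\times S^k\big)\cup\big(\partial T\times D^{k+1}\big)
$$
has an $O(k+1)$-invariant metric with $\Ric>0$ which agrees with $N\times S^k(\epsilon)$ for $r\geq r_0$.
\end{lemma}

\begin{proof}
Let $(D,g_D)$ be the geodesic ball of angular radius $\pi/4$ in $S^{k+1}(\sqrt2)$. Its boundary is the unit sphere, with $\II=1/\sqrt 2$. Let $f$ be the radial function on $D$ with $\Delta f=1$ and $f|_{\partial D}=0$, and let $c>0$ be its outward derivative. Put $\hat g=r_\epsilon^{-2}g_{r_\epsilon}$, and on $\partial T\times D$ consider
$$
g_D+e^{2\eta f}\hat g|_{\Pi}+e^{-2\eta'f}\hat g|_{\Pi^\perp}\, ,\qquad 0<\eta'\leq\eta\, .
$$
As $r_\epsilon\to0$ these metrics converge locally smoothly, uniformly in the base point, to the corresponding warped product on $D\times S^{q-1}\times\RR^{m-q}$. For small $\eta$ the limit has positive Ricci curvature along $D$ and $S^{q-1}$, and no mixed terms. Along $\RR^{m-q}$ its Ricci curvature is
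$$
\eta'\Big(1+\big((q-1)\eta-(m-q)\eta'\big)|\nabla f|^2\Big)>0\, .
$$
The principal curvatures of the boundary are $1/\sqrt2$ on $S^k$, $c\eta$ on $\Pi$, and $-c\eta'$ on $\Pi^\perp$. Fix a small $\eta$, then $\Lambda\geq q$ with $1/\Lambda<c\eta$, and then $\eta'$ with $c\eta'<\alpha_0/\Lambda$. For small $\epsilon$ this piece has $\Ric>0$, and Perelman's lemma glues it to the manifold of Lemma \ref{l:tube} with $\Phi=S^k$.
\end{proof}

\subsection{Twisting}

It remains to account for the bundle $\zeta$. Let $O(b)$, $b\geq 3$, act isometrically on a compact manifold $(M,g)$. We assume the action is locally modeled on $\RR^b\times\RR^j$, or on a half space, with the standard action on the first factor. Away from the fixed set the metric is then locally a warped product $g_Q+w^2g_{S^{b-1}}$ over the orbit space $Q$. For $0<\eta<1$ and $0<t\leq\infty$ put
\begin{align}\label{e:shrink}
g_t=g_Q+f(w)^2g_{S^{b-1}}\, ,\qquad f(w)=w\big(1+w^2/t^2\big)^{-\eta/2}\, .
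\end{align}
This is a smooth metric on $M$. Indeed, $w^2$ is smooth, $(f^2-w^2)/w^4$ is a smooth function of $w^2$, and $w^4g_{S^{b-1}}$ is the sum of the squares of the one-forms dual to the standard Killing fields.

Let $p:M\to Y$ be a smooth $O(b)$-invariant map, and let $\zeta$ be a rank $b$ bundle over $Y$ with a metric connection. Define $M_\zeta=p^*\mathrm{Fr}(\zeta)/O(b)$, where $\mathrm{Fr}(\zeta)$ is the orthonormal frame bundle and the action is diagonal. The horizontal spaces of the connection are complementary to the diagonal orbits. Lifting $g_t$ to them defines a smooth metric $g_t^\zeta$ on $M_\zeta$.

\begin{lemma}\label{l:twist}
Suppose $\Ric(g)\geq c$, and let $\delta>0$. For all sufficiently small $\eta$ the following hold:
\begin{enumerate}
\item $\Ric(g_t)\geq c-\delta$ for every $t$.
\item For all small $t$, we have $\Ric(g^\zeta_t)\geq c-2\delta$, and on each boundary component $|\II(g_t^\zeta)|\leq\max|\II(g)|+\delta$.
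\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mu=wf'/f=1-\eta w^2/(t^2+w^2)$ lies in $[1-\eta,1]$. Both $\mu$ and $f/w$ are positive and nonincreasing, so $f''\leq 0$. Also $f\leq\min(w,t^\eta w^{1-\eta})$. The horizontal and vertical Ricci curvatures of $g_t$ are
\begin{align*}
&\Ric(g_Q)-(b-1)\Big(\mu\frac{\nabla^2w}{w}+\frac{f''}{f}dw^2\Big)\, ,\\
&(b-2)\Big(\frac1{f^2}-\mu^2\frac{|\nabla w|^2}{w^2}\Big)-\mu\frac{\Delta w}{w}-\frac{f''}{f}|\nabla w|^2\, ,
\end{align*}
where the derivatives of $w$ are taken on $Q$. The tensor $\nabla^2w/w$ is bounded, since up to sign its values on unit vectors are sectional curvatures of $g$. Hence both expressions are bounded below by their values for $f=w$, minus $O(\eta)$. This proves the first claim.

On a dense open set, $g^\zeta_t$ is the connection metric on the sphere bundle of $p^*\zeta$ over $Q$, with fibers of radius $f$. Let $\Omega$ be the curvature of $p^*\zeta$. By the submersion formulas \cite[9.36]{Be}, the Ricci tensors of $g_t^\zeta$ and $g_t$ differ in adapted orthonormal frames by
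$$
O\big(f^2|\Omega|^2+f|\nabla\Omega|+|\Omega(\nabla f,\cdot)|\big)\, .
$$
Here $\Omega$ and $\nabla\Omega$ are bounded, as $\Omega$ is smooth on $M$. Moreover $dp(\nabla w^2)$ is smooth, $O(b)$-invariant and zero on the fixed set, so it is $O(w^2)$. Thus $|\Omega(\nabla f,\cdot)|=O(wf')=O(f)$, and the whole error tends to zero uniformly as $t\to 0$.

Finally, the horizontal part of $\II$ is the same as for $g$, the vertical principal curvature is multiplied by $\mu$, and the mixed part is $O(f|\Omega|)$.
\end{proof}

We now assemble these pieces.

\begin{proof}[Proof of Theorem \ref{t:construction}]
Put $a=l-1$ and $d=2a$, and fix $\Lambda\geq\max(l,8\sqrt d)$. In the first two steps we replace $\zeta$ by the trivial bundle $\RR^b$ and preserve the resulting $O(b)$ symmetry. Constructions at a point $x\in F$ are made $G_x$-equivariantly and then transported along its orbit.

\vskip2mm
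\noindent{\bf Step 1:}
Choose an invariant metric connection on $\xi$ which is flat over small disjoint balls around the points of $F$. We take the balls so small that the part of $B$ over their closures misses $Z$. Apply Lemma \ref{l:tube} to $F\subseteq U$ inside these balls, with $k=a+b$. Over $\{r\geq r_\epsilon\}$ give $B\times S^b$ the metric with base $\tilde g$, in which the fibers of $B$ have radius $\epsilon w$ and $S^b$ has radius $\epsilon t w$, where $0<t\leq 1$.

Over the balls this is the metric of Lemma \ref{l:tube} with $\Phi=S^a\times S^b(t)$. Elsewhere it is the product of $S^b(\epsilon t)$ with a connection metric $g_\epsilon$ on $B$. Fix $\epsilon$ so small that $\Ric(g_\epsilon)>0$ and that Lemma \ref{l:tube} applies. Then $\Ric>0$ for all $t\leq 1$. Up to scale, the boundary component at $x$ is
\begin{align}\label{e:link}
S^{u-1}\Big(\frac{\sin r_\epsilon}{r_\epsilon}\Big)\times S^a\times S^b(t)\, ,\qquad\text{with }|\II|\leq 2/\Lambda\, .
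\end{align}
For all small $t$ we may also apply Lemma \ref{l:drill} to $Z\subseteq(B,g_\epsilon)$, without affecting these boundary components. We obtain a metric with $\Ric>0$ on $\partial(Y\times D^{b+1})$ with the pieces $D^u\times S_x\times S^b$, $x\in F$, removed.

\vskip2mm
\noindent{\bf Step 2:}
Regard $D^u$ as a round hemisphere whose tangent space at the center $0$ is $T_xU$. Apply Lemma \ref{l:tube} to the point $(0,e)\in D^u\times S^b$, with $\Phi=S_x$. This gives a metric with $\Ric>0$ on
$$
C_x=\big((D^u\times S^b)\setminus\text{ball}\big)\times S_x\, .
$$
Its outer boundary is totally geodesic and is a product of three round spheres. Up to scale, its inner boundary is
\begin{align}\label{e:socket}
\big(S(T_xU\oplus\RR^b),\hat g\big)\times S_x\, ,\qquad\text{with }|\II|\leq2/\Lambda\, .
\end{align}
We take the ball so small that the linear path from $\hat g$ to the unit round metric has $\Ric\geq2$. This is possible as $a\geq 5$.

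The manifold $C_x$ does not depend on $t$, and the family (\ref{e:link}) satisfies the hypotheses of Lemma \ref{l:neck} for its outer boundary. Since $2/\Lambda<1/(2\sqrt d)$, for small $t$ we may glue each $C_x$ into the manifold of Step 1. Fix such a $t$. The result is a $G\times O(b)$-manifold $M$ with $\Ric>0$. It is $\partial(Y\times D^{b+1})$ with tubes around the spheres $S_x\times\{e\}$ removed, and its boundary components are, up to scale, those of (\ref{e:socket}).

\vskip2mm
\noindent{\bf Step 3:}
Choose a smooth $O(b)$-invariant $G$-map $p:M\to Y$, equivariantly homotopic to the projection, which on (\ref{e:socket}) is the projection to $S_x$. Give $\zeta$ an invariant metric connection. Then $M_\zeta$ is $\partial W_0$ with tubes around the spheres $S_x\times\{e\}$ removed.

From now on $t$ denotes the parameter in (\ref{e:shrink}). Apply Lemma \ref{l:twist}, with one small $\eta$, to $M$, to its boundary components, and to the metrics $\hat g$. For all $t$ below some $t_0$, the metric $g^\zeta_t$ has $\Ric>0$. With the scaling of (\ref{e:socket}), its boundary component at $x$ has $|\II|\leq 3/\Lambda$, and the induced metric $\gamma_t$ has $\Ric\geq 1$. This $\gamma_t$ is a connection metric on
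$$
S(T_xU\oplus\zeta|_{S_x})\to S_x\, ,
$$
with round base and fiber metric $\hat g_t$. Here $\Ric(\hat g_t)>0$ for every $0<t\leq\infty$. By (\ref{e:shrink}), the volume of $\gamma_t$ increases with $t$ and tends to $0$ as $t\to 0$.

\vskip2mm
\noindent{\bf Step 4:}
We deform $\gamma_{t_0}$ through invariant metrics with $\Ric>0$. First shrink the fibers by a constant factor. Next deform the fiber metric through $\hat g_t$, $t_0\leq t\leq\infty$, to $\hat g$, and then linearly to the round metric. Finally deform the connection linearly to the flat one defined by $\tau_x$. Apart from the initial shrinking this is a compact family of connection metrics, so $\Ric>0$ throughout if the fibers were made small enough.

The path ends at a product of round metrics on $S_x\times S(\xi_x)$. This is the totally geodesic boundary of $D(\xi_x)\times S(\xi_x)$, where $D(\xi_x)$ is a hemisphere. By Lemma \ref{l:neck}, for small $t$ this manifold has a metric with $\Ric>0$, boundary metric $\gamma_t$, and $\II\geq 1/(2\sqrt d)>3/\Lambda$. Gluing these pieces to $M_\zeta$ gives the required metric on $\partial W$.
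\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:topology}

Only the implication from the second statement to the third needs proof, so let $G$ satisfy (\ref{con:abelian}) and (\ref{con:involution}). Its Sylow subgroups $G_p$ are cyclic, or generalized quaternion for $p=2$. We let $\iota$ be the central involution if $|G|$ is even, and the identity otherwise. We construct the data (a)--(d) in order and then identify $\partial W$.

\subsection{The Base Sphere}

We use the theorem that a solvable group is linear if and only if all its subgroups of order $pq$ are cyclic, for all primes $p,q$, see \cite[Theorem 6.1.11]{Wo}. Call a subgroup \emph{bad} if it is nonabelian of odd order $pq$. Under our hypotheses, a solvable subgroup of $G$ is linear exactly when it contains no bad subgroup. In particular every $2$-hyperelementary subgroup, that is, every subgroup with a cyclic normal subgroup of $2$-power index, is linear.

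\begin{lemma}\label{l:rep}
There is a unitary representation $V$ of $G$, with $\dim_\CC V\geq 2$, such that:
\begin{enumerate}
\item The stabilizer of each nonzero vector is linear.
\item Each Sylow subgroup fixes a nonzero vector.
\item $\iota$ acts trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property passes to sums and subrepresentations. It is therefore enough to find, for each prime $p$, a representation with this property in which $G_p\langle\iota\rangle$ fixes a nonzero vector. We then take the sum, pass to the $\iota$-fixed subspace, and double it.

Suppose first that $G$ is solvable, and let $\ZZ_p\rtimes\ZZ_q$ be bad, so that $p\geq 7$. The Fitting subgroup of $G$ is the product of a cyclic group of odd order and a cyclic or generalized quaternion $2$-group. The subgroup $\ZZ_p$ centralizes the first factor because it lies in $[G,G]$. It centralizes the second because the order of its automorphism group involves only the primes $2$ and $3$. The Fitting subgroup contains its centralizer, so $\ZZ_p$ lies in the first factor and is normal in $G$.

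Let $A$ be the product of all these subgroups $\ZZ_p$. It is cyclic and normal. Induce a faithful character of $A$ to $G$. In the result no bad subgroup fixes a nonzero vector, while every subgroup of order prime to $|A|$ does. This deals with the primes not dividing $|A|$.

Now let $\mathcal Q$ be the set of primes $q$ occurring above. For $q\in\mathcal Q$ the subgroups of order $q$ are conjugate, so none of them centralizes $A$. In particular $q$ does not divide $2|A|$. The abelian group $G/C_G(A)$ has a character which is faithful on its Sylow $q$-subgroups for $q\in\mathcal Q$ and trivial on the others. This character is nontrivial on every bad subgroup, and trivial on $G_p\langle\iota\rangle$ when $p$ divides $|A|$. The solvable case follows.

Suppose next that $G=SL_2(s)$, with $s\geq5$ prime. A subgroup of order prime to $s$ is linear, because the standard representation lifts to characteristic zero and a nontrivial semisimple element has no eigenvalue $1$. A proper subgroup of order divisible by $s$ lies in a Borel subgroup, because two distinct Sylow $s$-subgroups generate $G$.

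For the prime $s$, let $\theta$ be a character of the diagonal torus whose kernel is its Sylow $2$-subgroup. Induce $\theta$ from the Borel subgroup, and remove the trivial summand if $\theta=1$. The resulting representation has no $G$-fixed vector, and $\iota$ acts trivially. Its $\ZZ_s$-fixed subspace is nonzero, and the torus acts there by $\theta^{\pm1}$. So a stabilizer of order divisible by $s$ is $2$-hyperelementary, and all stabilizers are linear.

For the other primes, take the discrete series representation associated with a character $\omega$ of the nonsplit torus with kernel $\{\pm1\}$. It factors through $PSL_2(s)$, where its character is $s-1$ at the identity and
$$
-1\, ,\qquad 0\, ,\qquad -\omega(t)-\omega(t)^{-1}
$$
at nontrivial unipotent, split and nonsplit elements $t$, respectively. There is no nonzero $\ZZ_s$-fixed vector, so all stabilizers are linear. Consider the sum of the character over a Sylow $p$-subgroup of $PSL_2(s)$, $p\neq s$. It is $s-1$ if all elements are split, and $s+1$ if the subgroup is a nontrivial subgroup of the nonsplit torus. In the remaining case $p=2$ and $s\equiv3\bmod 4$, the subgroup is dihedral; its rotations contribute $s+1$ and each reflection contributes $2$. The sum is always positive, so there is a fixed vector.

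Finally, let $G$ be any nonsolvable group satisfying our hypotheses. By Suzuki's theorem \cite{Su} it has a normal subgroup $G'=O\times SL_2(s)$ of index at most two, where $s\geq5$ is prime and $O$ is solvable of order prime to $|SL_2(s)|$. Every subgroup of $G'$ is a product of subgroups of the factors. If these are linear then so is their product, by taking a tensor product. All elements of prime order lie in $G'$, so a subgroup $H\leq G$ is linear when $H\cap G'$ is, by inducing a free representation. Hence we may take the tensor product of the representations already found for $O$ and $SL_2(s)$ and induce it to $G$.
\end{proof}

We define
$$
U=S(V\oplus V)\, ,\qquad U_0=S(V\oplus 0)\, ,\qquad U_1=S(0\oplus V)\, .
$$
Then $u=\dim U$ is odd, and $U_0,U_1$ have dimension at least three. By Lemma \ref{l:rep} the sizes of the orbits in $S(V)$ have greatest common divisor one. Each orbit has infinitely many disjoint copies under multiplication by unit scalars. We may therefore choose a finite invariant set $F\subseteq U_1$ and signs $\sigma_x=\pm1$, constant on orbits, with
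\begin{align}\label{e:signs}
\sum_{x\in F}\sigma_x=1\, .
\end{align}

Such a signed set also gives an equivariant map of degree zero. These maps go back to Conner and Floyd \cite{CF}; for their use in removing obstructions see \cite{Ba}, \cite{AKS}.

\begin{lemma}\label{l:zero}
Let $S$ be $U$ or $U_0$. There is a smooth $G$-map $\Psi:S\to S$ of degree zero. Every finite free $G$-complex has a $G$-map to $S$. For $H\leq G$, any two $H$-maps from a finite free $H$-complex to $S$ become $H$-homotopic after composition with a power of $\Psi$.
\end{lemma}

\begin{proof}
Take a signed set in $S$ satisfying (\ref{e:signs}), and collapse the boundaries of small balls around its points. This maps $S$ onto a copy of $S$ with a sphere $T_xS\cup\{\infty\}$ attached at each $x$. Map this sphere to $S$ by inverse stereographic projection from $x$. After reflecting the $G_x$-fixed direction $ix$ if necessary, this map has degree $-\sigma_x$. The total degree is zero, and we smooth equivariantly.

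Suppose an equivariant map to $S$ is defined on a subcomplex of a free complex. After composition with $\Psi$, it is null-homotopic on the boundary of any cell attached to that subcomplex. It then extends over this cell, and by equivariance over its orbit. Induction over the orbits of cells proves the second claim. Applied to a product with an interval, it proves the third.
\end{proof}

\subsection{The Sphere Bundle}

Every linear subgroup $H\leq G$ has a free complex representation $\rho_H$ with rational character, obtained by adding Galois conjugates. Taking multiples, we give all the $\rho_H$ the same complex dimension $D$. An element of order $j$ has each primitive $j$-th root of unity as an eigenvalue with the same multiplicity, and no other eigenvalues. Its trace thus depends only on $j$, so the $\rho_H$ are compatible under restriction and conjugation.

By L\"uck and Oliver \cite[Theorem 2.7]{LO}, a common multiple of any compatible system of representations of the stabilizers of a finite $G$-complex is realized by the fibers of a $G$-vector bundle. After enlarging $D$, we thus have a complex $G$-vector bundle over $U$ with fiber $\rho_{G_x}$ at $x$. The action on its sphere bundle is free; compare \cite{AS}.

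By Swan \cite{Sw}, for some even $d_0\geq4$ there is a finite free $G$-complex $K_0$ of dimension $d_0-1$ which is homotopy equivalent to $S^{d_0-1}$. Recall that an oriented free $H$-complex homotopy equivalent to $S^{j-1}$ is classified by its $k$-invariant, a generator of $H^j(H;\ZZ)\cong\ZZ/|H|$. This invariant is multiplicative under joins. An $H$-map between two such complexes with the same $k$-invariant has degree $1$ modulo $|H|$.

Let $\varphi$ be Euler's function, and let $l$ be any positive multiple of
\begin{align}\label{e:l}
l_0=2D\cdot d_0\cdot\varphi(|G|)\cdot2^u\, .
\end{align}
Put $a=l-1$ and $b=l-u$. Both are odd, and $b\geq 2u$. Let $\xi^0$ be the sum of $l/2D$ copies of the bundle above, and let $K\simeq S^a$ be the join of $l/d_0$ copies of $K_0$. Any two generators of $H^{2Dd_0}(H;\ZZ)$ have the same $\varphi(|G|)$-th cup power. Hence, for every linear $H\leq G$,
\begin{align}\label{e:kinv}
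K\ \text{ and }\ S(\rho_H^{\oplus l/2D})\ \text{ have the same $k$-invariant over }H\, .
\end{align}

\begin{lemma}\label{l:trivial}
For some $j\geq1$, the bundle $\xi=(\Psi^j)^*\xi^0$ admits a $G$-map $\Theta:U\times K\to S(\xi)$ over $U$ which has degree one on each fiber.
\end{lemma}

\begin{proof}
By Lemma \ref{l:zero} there is a $G$-map $s:K\to U$, and for some $j\geq 1$ the maps $(x,z)\mapsto\Psi^j(x)$ and $(x,z)\mapsto\Psi^js(z)$ are $G$-homotopic on $U\times K$. Since $K$ is free of dimension $a$, the map $\Psi^js$ has an equivariant lift $\tilde s:K\to S(\xi^0)$. Lifting the homotopy gives a $G$-map $\Theta:U\times K\to S(\xi)$ over $U$. Its degree on the fibers is the integer $\tilde s_*[K]\in H_a(S(\xi^0))=\ZZ$.

Looking at a point fixed by $G_p$ and using (\ref{e:kinv}), we see that this degree is $1$ modulo $|G_p|$, and hence modulo $|G|$. The coefficients of the fundamental cycle of $K$ are constant on orbits of top cells and have greatest common divisor one. By changing the lift $\tilde s$ on these orbits we can thus change the degree by any multiple of $|G|$, and so make it one.
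\end{proof}

This $\xi$ is our datum (b). Its fiber at $x$ is $\rho_{G_x}^{\oplus l/2D}$, so $G$ acts freely on $B=S(\xi)$. The map $\Theta$ is a homotopy equivalence of free $G$-complexes, and hence a $G$-homotopy equivalence. The same holds for its restriction over $U_0$. If we forget the action, $\xi$ is trivial, since $\Psi$ is null-homotopic.

\subsection{The Submanifold}

We use the following criterion of Madsen, Thomas and Wall \cite[\S4]{MTW}, see also \cite[\S6]{Hb}. Consider a degree one normal map from a closed manifold to a finite Poincar\'e complex of odd dimension at least five with finite fundamental group. Suppose that the covers of the complex corresponding to $2$-hyperelementary subgroups are homotopy equivalent to closed manifolds. Suppose also that the surgery obstruction vanishes on the cover corresponding to a Sylow $2$-subgroup. Then the map is normally cobordant to a homotopy equivalence.

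\begin{lemma}\label{l:Z}
There is an invariant homotopy sphere $Z^a\subseteq B|_{U_0}$ representing a generator of $H_a(B)$. If $Y$ is the complement in $B$ of a thin tube around $Z$, then $S_x\to Y$ is a homotopy equivalence for each $x\in U_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:zero} there is a $G$-map $s:K\to U_0$ which is $G_2$-homotopic to the constant map at a $G_2$-fixed point $x_0$. Its graph is a section of the linear sphere bundle
$$
\cX=(U_0\times K)/G\to K/G\, .
$$
This section and its antipode split $\cX$ into two disc bundles $D_+\cup D_-$, of rank at least three.

Put $B_0=B|_{U_0}$, and let $h:B_0\to U_0\times K$ be a $G$-homotopy inverse of $\Theta$. We may take its first component to be the bundle projection. Making $h/G$ transverse to the section gives a degree one normal map to $K/G$. On the cover corresponding to $G_2$, the section can be moved to $\{x_0\}\times K/G_2$ by an isotopy of bundle automorphisms. So on this cover the normal map is normally cobordant to the homotopy equivalence $S_{x_0}/G_2\to K/G_2$. By (\ref{e:kinv}), $K/H$ is homotopy equivalent to a manifold for every $2$-hyperelementary $H$. The criterion above gives a normal cobordism to a homotopy equivalence $P\to K/G$, with $P$ a smooth closed manifold.

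We embed $P$ by the usual argument in codimension at least three, see \cite[Chapter 11]{W}. Pull $D_+$ back to the normal cobordism, and attach the result to $(B_0/G)\times[0,1]$ along the preimage of $D_+$ in the top end. This gives a normal cobordism over $\cX\times[0,1]$ from $B_0/G$ to a manifold $D_P\cup C$. Here $D_P$ is a disc bundle over $P$, mapping to $D_+$ by a homotopy equivalence of pairs, and $C$ maps to $D_-$.

The map $\pi_1(D_-)\to\pi_1(\cX\times[0,1])$ is an isomorphism. By the $\pi$-$\pi$ theorem \cite[Theorem 3.3]{W}, in its version for homotopy equivalences, surgery relative to $B_0/G$ and $D_P$ turns our cobordism into an $h$-cobordism. Now $\pi_1(C)=G$, so we can cancel its Whitehead torsion by attaching an $h$-cobordism along $C$ which is trivial over $\partial C$. The $s$-cobordism theorem then embeds $P$ in $B_0/G$, in the homotopy class corresponding to the section. We let $Z$ be its preimage in $B_0$. It is a homotopy sphere and generates $H_a(B)$.

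We have $B\simeq S^u\times S^a$, and $Y$ is simply connected by general position. The groups $H_i(B,Y)\cong H_{i-u}(Z)$ vanish except for $i=u$ and $i=u+a$. In these degrees $H_i(B)\to H_i(B,Y)$ is an isomorphism, by Poincar\'e duality. So $Y$ has the homology of $S^a$ and $H_a(Y)\cong H_a(B)$, which proves the last claim.
\end{proof}

\subsection{The Framings}

For $x\in U$ write $T_xU=\RR\, ix\oplus R_x$, where $R_x$ is the complex orthogonal complement of $x$ in $V\oplus V$.

\begin{lemma}\label{l:frames}
There is a smooth $G$-equivariant family of isometric embeddings
$$
E_y:R_x\to y^\perp\subseteq\xi_x\, ,\qquad x\in U\, ,\quad y\in S_x\cap Y\, .
$$
\end{lemma}

\begin{proof}
We need a section of a bundle over $Y/G$ with fiber the Stiefel manifold $O(a)/O(b)$. We first find one over $Y/G_2$. Let $x\in U_1$ be fixed by $G_2$. By Lemma \ref{l:Z}, the inclusion $S_x/G_2\to Y/G_2$ is a homotopy equivalence, so it suffices to work over $S_x$.

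The group $G_2$ acts on the Clifford algebra $Cl(R_x)$, with $\iota$ acting trivially. The character of $\rho_{G_2}$ vanishes outside $\{1,\iota\}$. Therefore
$$
Cl(R_x)\otimes_\RR\rho_{G_2}\cong\rho_{G_2}^{\oplus2^{u-1}}\, .
$$
By (\ref{e:l}), $\xi_x$ is a sum of copies of this representation. Clifford multiplication $E_y(v)=v\cdot y$ is then a $G_2$-equivariant family as required.

The fiber $O(a)/O(b)$ is $(b-1)$-connected, and $\dim Y=a+u\leq 2b-1$. In this range a section exists if and only if the stable cohomotopy Euler class vanishes, see \cite[\S3]{KW}. This class is natural under pullback. It lies in a twisted cohomology group which is filtered by subquotients of the groups
$$
H^i\big(Y/G;\pi^{\rm st}_{i-1}(O(a)/O(b))\big)\, ,\qquad i\leq 2b-1\, ,
$$
with local coefficients. Below degree $2b$ the Stiefel manifold has the homology of $\RR P^{a-1}/\RR P^{b-1}$. Since $a$ and $b$ are odd, its reduced homology groups, and hence its stable homotopy groups, are finite $2$-groups in these degrees.

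Pullback to $Y/G_2$ followed by transfer acts on each subquotient as multiplication by the odd number $[G:G_2]$. Pullback is therefore injective. The Euler class vanishes over $Y/G_2$, so it vanishes over $Y/G$.
\end{proof}

Let $\zeta_y$ be the orthogonal complement of $\RR y\oplus E_y(R_x)$ in $\xi_x$. This defines a $G$-vector bundle $\zeta$ of rank $b$ over $Y$. Over all of $Y$ we have two equivariant isometries $\tau^\pm:TU\oplus\zeta\to\xi$, given at $y\in S_x$ by
\begin{align}\label{e:tau}
\tau^\pm(c\,ix+v,z)=\pm c\,y+E_y(v)+z\, ,\qquad c\in\RR\, ,\ v\in R_x\, ,\ z\in\zeta_y\, .
\end{align}
For $x\in F$ we let $\tau_x$ be $\tau^+$ or $\tau^-$ according to the sign $\sigma_x$. This completes the data (a)--(d).

\subsection{Identification of the Boundary}

\begin{lemma}\label{l:sphere}
For these data, $\partial W$ is diffeomorphic to $S^{2l-1}$, and $G$ acts freely on it.
\end{lemma}

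\begin{proof}
The part of $\partial W$ lying in $W_0$ maps equivariantly to $B$, and the rest consists of the pieces $D(\xi_x)\times S(\xi_x)$. So the action is free. From now on we forget it.

By van Kampen's theorem $\partial W_0$ is simply connected, and hence so is $\partial W$. By Lemma \ref{l:Z}, $W$ is homotopy equivalent to $S^a$ with one $l$-cell attached by a map of degree one for each $x\in F$. Its reduced homology is thus concentrated in degree $l$, where
$$
H_l(W)=\Big\{c\in\ZZ^F:\sum c_x=0\Big\}\, .
$$
We claim that, for a suitable orientation of $W$, the intersection form is
\begin{align}\label{e:form}
c\cdot c'=\sum_{x\in F}\sigma_xc_xc'_x\, .
\end{align}

To represent $c$, take the core of the handle at $x$ with multiplicity $c_x$, and extend it by $S_x\times[0,e]$ to the zero section of $W_0$. Close it up with the part of $B$ lying over a $1$-chain in $U_1$ with boundary $\sum c_xx$. For $c'$ do the same with the points $x$ replaced by $e^{i\delta}x$, where $\delta>0$ is small. Since $\dim U_1\geq3$, the two $1$-chains can be taken disjoint, and then the two cycles do not meet in $W_0$.

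By (\ref{e:tau}), in the coordinates of the handle at $x$ the displaced attaching sphere is the graph of $y\mapsto\sigma_x\delta y$. We fill it by the graph of the same linear map. This meets the core once, transversally, and positively for the product orientation of $\xi_x\times\xi_x$, because $l$ is even. The isometry $\tau^+$ is defined over the connected manifold $Y$, and $\tau^-$ differs from it by a reflection. We can thus orient $W$ so that its orientation on each handle is $\sigma_x$ times the product orientation. This proves (\ref{e:form}).

By (\ref{e:signs}), the form (\ref{e:form}) on all of $\ZZ^F$ is unimodular of signature one. The vector $(\sigma_x)_{x\in F}$ has square one, and its orthogonal complement is $H_l(W)$. So the intersection form of $W$ is unimodular of signature zero. In particular $\partial W$ is a homotopy sphere.

Next we check that $W$ is stably parallelizable. At a point over $y\in S_x$, the tangent space of $W_0$ is
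$$
(y^\perp\oplus\RR e)\oplus(T_xU\oplus\zeta_y)\, .
$$
Sending $e$ to $-y$ and using $\tau^+$ identifies $TW_0$ with the trivial bundle $\xi\oplus\xi$. When $\sigma_x=1$, this framing agrees with the product framing of the handle along the attaching sphere. When $\sigma_x=-1$, the two differ by the map $S^{l-1}\to O(l)$ sending $y$ to the reflection in $y^\perp$. This is a clutching map for $TS^l$, so it is stably homotopic to a constant. The framing therefore extends stably over all the handles.

Thus $\partial W$ is a homotopy sphere of dimension $2l-1\equiv3\bmod 4$, at least seven, which bounds a stably parallelizable manifold of signature zero. By Kervaire and Milnor \cite[Theorem 7.5]{KM} and the $h$-cobordism theorem, it is the standard sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N(G)=2l_0$, with $l_0$ as in (\ref{e:l}). Every positive $n\equiv-1\bmod N(G)$ has the form $2l-1$ with $l$ a multiple of $l_0$. By Lemma \ref{l:sphere}, $\partial W$ is $S^n$ with a free action of $G$. By Theorem \ref{t:construction} it has an invariant metric of positive Ricci curvature.
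\end{proof}

\end{document}
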